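\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{From a Chain to Its Dual: Global Continuation of the Chain Choreographies of the $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Newtonian problem of $N\ge3$ equal masses, we continue the linear chain choreographies globally in the frequency of a rotating frame. Chains come in $2^{N-1}$ types. With at most $N2^{N/2}$ explicit exceptions, and none if $N$ is prime, each type contains a chain whose continuation class contains a chain of the dual type, regularized binary collisions being allowed on the way. For large $N$ and almost every type, the connection is a continuous path without collisions. This gives exponentially many analogues of Marchal's $P_{12}$ family. We also prove that for every $N$, even or odd, the regular $N$-gon continues to a non-circular chain, again allowing regularized collisions. For $N=4$ this chain has the type and the symmetries of Gerver's super-eight. The proofs use no computer.
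\end{abstract}

\begin{center}
{\bf\small Key words:} {\small $N$-body problem, linear chains, continuation class,\\ relative choreography, Leray--Schauder degree}
\end{center}

\section{Introduction}

Soon after the figure eight of Moore \cite{Moore} was proven to exist by Chenciner and Montgomery \cite{CM}, Gerver and Sim\'o found numerically a large family of similar orbits \cite{CGMS,Simo}. In these \emph{linear chains}, $N$ equal masses travel along a string of loops symmetric about an axis. The circle has one loop, the eight has two, and Gerver's four body super-eight has three. A chain of period $2\pi$ is labelled by its \emph{type} $\xi\in\{\pm1\}^{N-1}$. Here $\xi_k$ is the side of the axis on which a body lies at time $k\pi/N$ after leaving the tip. The \emph{dual type} is
\[
\xi^*_k=(-1)^k\xi_k .
\]
For three bodies, the dual of the circle is the eight.

Marchal \cite{Marchal} conjectured that the Lagrange triangle can be deformed into the eight through \emph{relative choreographies}, that is, solutions which are choreographies in a rotating frame. Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James proved this with computer assistance \cite{Source}. Computations of Chenciner and F\'ejoz \cite{CF} suggest that Marchal's family belongs to a much larger network, which involves longer chains. They also explain that global minimization of the action cannot reach these chains.

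Yu \cite{Yu1,Yu2} therefore minimized the action under the topological constraint $\xi$, in a frame of frequency $\Omega\in[0,N]$. He obtained the following.
\begin{itemize}
\item \textbf{Chains at the two ends:} the minimizers are chains of type $\xi$ for $\Omega=0$, and of type $\xi^*$ for $\Omega=N$.
\item \textbf{Possible collisions in between:} a minimizer with collisions is horizontal, and its collisions are binary and regularizable.
\end{itemize}
These minimizers are found separately for each $\Omega$. Yu asks whether the solutions can be shown to depend on a parameter with some kind of continuity \cite[Section 2, Question (IV)]{Yu2}. Without it, the two chains are not known to be connected. We prove that a connection exists. The following summarizes Theorems \ref{thm:dual}, \ref{thm:free} and \ref{thm:polygon}.

\begin{theorem}\label{thm:intro}
Let $N\ge3$.
\begin{enumerate}
\item[(a)] For all but at most $N2^{N/2}$ types $\xi$, and for all types if $N$ is prime, some chain of type $\xi$ and some chain of type $\xi^*$ lie in the same continuation class.
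\item[(b)] If $N$ is large, then for all types except a proportion $O(e^{-cN^{1/4}})$, two such chains are joined by a continuous path of collision-free relative choreographies.
\item[(c)] The continuation class of the regular $N$-gon contains a non-circular chain. For $N=4$ it contains one with the type and the symmetries of the super-eight.
\end{enumerate}
\end{theorem}

In (a) and (c), a continuation class is built from connected sets of solutions, whose horizontal members may have regularized binary collisions. The type is constant along any collision-free family with the symmetry of the chains. So for $\Omega\in N\Z$, the types $\xi$ and $\xi^*$ are the only ones that such a family can visit, and (b) shows that almost always both are visited. Counting types up to sign, reversal and duality, (b) gives at least $(1-o(1))2^{N-4}$ families.

Two limitations should be stated. We do not prove that a chain is determined by its type, so our families need not consist of Yu's minimizers. Also, for $N\ge5$ we determine the type of the chain in (c) only up to two possibilities.

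The proof has five steps.
\begin{enumerate}
\item \textbf{Vertical stability:} we work with loops on which the action cannot be lowered, to second order, by adding an even coordinate. This one inequality bounds the potential and keeps the bodies apart, except for mirror pairs at the symmetric times.
\item \textbf{Elimination of the vertical coordinate:} for a given horizontal motion there is exactly one optimal monotone vertical motion, and the resulting loop is vertically stable. Thus the bounds of the first step apply to \emph{all} critical points of the reduced action.
\item \textbf{Desingularization:} a logarithmic barrier prevents the remaining collisions. A Sturm comparison and the Laplace vector describe what happens when the barrier is removed.
\item \textbf{Degree:} the reduced problem has degree one for each type, which produces connected sets of solutions.
\item \textbf{Exclusion of collisions:} for a typical type, horizontal solutions occur only for $\Omega$ very near $0$ or $N$. There a positivity argument shows that they do not collide.
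\end{enumerate}

Section \ref{sec:setup} turns the problem into a functional equation. Section \ref{sec:branch} describes its solution set and computes the degree. The main results are proven in Section \ref{sec:main}, and Section \ref{sec:future} lists what remains open.

\subsection{Some historical remarks}

The super-eight was established by Kapela and Zgliczy\'nski \cite{KZ} with a computer, and by Shibayama \cite{Shibayama} variationally. Chains of every type are due to Yu \cite{Yu1}. Garc\'ia-Azpeitia and Ize \cite{GI} applied equivariant degree to the Lyapunov families of the polygon. Their theorem is a global alternative, which does not say where a branch ends. Numerical connections between polygons and eights appear in \cite{CF,MarchalI}. More recently, Stavriianov \cite{Stav} gave a computer-assisted proof that the minimizing three body eight is unique, and Sakaguchi \cite{Sakaguchi} constructed relative choreographies of mountain pass type. We know of no earlier proof that a chain other than a circle or an eight can be continued globally.

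Several ideas used below come from elsewhere. The symmetry class and the sign constraints are those of \cite{Yu2}. That paper also proves, for minimizers, the monotonicity of the vertical coordinate, planarity at $\Omega=0,N$, and the description of collisions. Our task is to obtain these properties for a class of critical points large enough to carry a degree. Convexity of the potential in the squared distances was used in \cite{BT,CF}. Penalizing collisions, and controlling the limit through a second variation, is in the spirit of Bahri and Rabinowitz \cite{BR} and Tanaka \cite{Tanaka}. The passage from degree to connected sets is the Leray--Schauder continuation principle \cite{Deimling}.

\section{Reformulation as a functional equation}\label{sec:setup}

We take unit masses and unit gravitational constant, and write $\R^3=\C\times\R$. Put
\[
\tau=2\pi/N,\qquad s_k=k\pi/N .
\]
The points $s_1,\dots,s_{N-1}$ are called \emph{nodes}. The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2(0,\pi)$. Positive constants $c,C$ are absolute, while $c_N,C_N$ depend only on $N$.

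\subsection{Symmetry reduction}

A \emph{loop} is a $2\pi$-periodic $H^1$ map $U=(X,z)$, with $X=x+iy$, such that $x$ and $z$ are even with mean zero and $y$ is odd. Given $\Omega\in[0,N]$, it defines the motion
\[
q_j(t)=\big(e^{-i\Omega t}X(t+j\tau),\,z(t+j\tau)\big),\qquad j\in\Z/N\Z .
\]
Newton's equations become
\begin{equation}\label{eq:newton}
\big((\partial_t-i\Omega)^2X,\ z''\big)=\sum_{k=1}^{N-1}\frac{U(\cdot+k\tau)-U}{|U(\cdot+k\tau)-U|^3}.
\end{equation}
Throughout, we write
\[
V=X'-i\Omega X,\qquad u=-x',\qquad p=-z' .
\]
We fix the center of mass by taking $X$ in the real Hilbert space
\[
H=\Big\{X=\sum_{l\notin N\Z}c_le^{ilt}\ :\ c_l\in\R,\ \|X'\|<\infty\Big\},
\]
with norm $\|X'\|$. Each type $\xi$ defines a nonempty open convex cone
\[
\cO_\xi=\{X\in H:\ \xi_k\,y(s_k)>0\text{ for }1\le k\le N-1\}.
\]
A \emph{chain of type $\xi$} is a collision-free solution with $\Omega=0$ and $X\in\cO_\xi$, such that $(x,z)=(a_1\zeta,a_2\zeta)$, where $(a_1,a_2)$ is a constant unit vector and $\zeta'<0$ on $(0,\pi)$. It is a planar choreography. We use the same name for the motion $q$.

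Pairs of bodies are parameterized by $P=\{1,\dots,N-1\}\times[0,\pi]$, with the measure $d\mu=\frac12\sum_k dt$. For $(k,t)\in P$, set
\[
\Delta f=f(t+s_k)-f(t-s_k),\qquad r=|\Delta U|,\qquad I=\big[\,|t-s_k|,\ \pi-|\pi-t-s_k|\,\big].
\]
Every mutual distance of the motion is a value of $r$. The endpoints of $I$ are the distances from $t\pm s_k$ to $2\pi\Z$. Hence $\Delta f=\int_If'$ for even $f$, and $I$ has length
\[
d=2\min(t,\pi-t,s_k,\pi-s_k).
\]
This length vanishes only at $t=0$ and $t=\pi$, where $r=2|y(s_k)|$ and $r=2|y(s_{N-k})|$ respectively. The points $(k,t)$ and $(N-k,\pi-t)$ have the same $I$ and the same $r$.

Equation \eqref{eq:newton} is the Euler--Lagrange equation of
\[
\cA(U)=\tfrac12\|V\|^2+\tfrac12\|p\|^2+\int_P r^{-1}\,d\mu .
\]
A collision-free loop $U$ defines the quadratic form
\[
Q(\tilde U)=\|\tilde V\|^2+\|\tilde p\|^2-\int_Pr^{-3}|\Delta\tilde U|^2\,d\mu .
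\]
Strict convexity of $s\mapsto s^{-1/2}$ gives, for every loop $\tilde U$,
\begin{equation}\label{eq:convex}
\cA(\tilde U)-\cA(U)\ge\tfrac12Q(\tilde U)-\tfrac12Q(U),\quad\text{with equality only if }\tilde r\equiv r .
\end{equation}

\subsection{Vertically stable loops}

To a loop we attach the symmetric integral operator
\[
Kf(s)=\int_{\{I\ni s\}}r^{-3}\Big(\int_If\Big)\,d\mu,\qquad s\in(0,\pi),
\]
whose kernel is nonnegative. We call the loop \emph{vertically stable}, or simply \emph{stable}, if
\begin{equation}\label{eq:stable}
\langle Kf,f\rangle=\int_Pr^{-3}\Big(\int_If\Big)^2d\mu\le\|f\|^2\qquad\text{for all }f\in L^2(0,\pi).
\end{equation}
Then $0\le K\le1$ on $L^2(0,\pi)$. This notion is unrelated to dynamical stability.

Testing the $z$ and $x$ components of \eqref{eq:newton} against even functions shows that they are equivalent, respectively, to
\begin{equation}\label{eq:K}
p=Kp\qquad\text{and}\qquad u=Ku+g,\quad g(s)=2\Omega y(s)-\Omega^2\int_0^sx .
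\end{equation}

\begin{lemma}\label{lem:bounds}
Let $U$ be stable.
\begin{enumerate}
\item[(i)] $\int_{\{d\le\delta\}}r^{-3}d^2\,d\mu\le C\min(1,N\delta)$ for $0<\delta\le\pi$.
\item[(ii)] $\int_Pr^{-1}d\mu\le CN^{2/3}\log N$.
\item[(iii)] If $\|V\|^2+\|p\|^2\le E$ with $E\ge1$, then $r\ge c\,d/E$ on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Taking for $f$ the indicator of an interval $J$ gives $\int_{\{I\subset J\}}r^{-3}d^2\,d\mu\le|J|$. There are $C/\delta$ intervals of length at most $2\delta$ such that every $I$ with $d\le\delta$ lies in one of them. If $\delta\le\pi/N$, every such $I$ is centered at a node, and $N-1$ intervals suffice.

(ii) We have $\mu\{d\le\delta\}\le N\delta$. By (i) and H\"older's inequality,
\[
\int_{\{\delta/2<d\le\delta\}}r^{-1}d\mu\le C\Big(\frac{\min(1,N\delta)}{\delta^2}\Big)^{1/3}(N\delta)^{2/3}=CN^{2/3}\min(1,N\delta)^{1/3}.
\]
Now sum over $\delta=2^{-j}\pi$, $j\ge0$.

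(iii) Fix $k$ and put
\begin{equation}\label{eq:D}
D(t)=(D_h,D_z)=(e^{-i\Omega t}\Delta X,\ \Delta z).
\end{equation}
Then $r=|D|$ and $\int_0^\pi|D'|^2\le CE$. Let $r_0,I_0,d_0$ be the values at $t_0\in(0,\pi)$, and let $0<\eta\le d_0/4$. For $|t-t_0|\le\eta$ we have $r\le r_0+C\sqrt{E\eta}$ and $|I\cap I_0|\ge d_0/2$. Testing \eqref{eq:stable} with the indicator of $I_0$ gives
\[
r_0+C\sqrt{E\eta}\ge(\eta d_0/4)^{1/3}.
\]
Choose $\eta=c\,d_0^2/E^3$ with $c$ small.
\end{proof}

We call a function \emph{locally positive} if it has a positive lower bound, almost everywhere, on each compact subset of $(0,\pi)$. The next lemma is of Perron--Frobenius type.

\begin{lemma}\label{lem:PF}
For any loop, if $f\ge0$, $f\ne0$ and $f\ge Kf$, then $f$ is locally positive. If the loop is stable, then $\ker(1-K)$ is trivial or is spanned by a locally positive function.
\end{lemma}

\begin{proof}
The intervals $I$ with $k=1$ show that each point of $(0,\pi)$ has a neighborhood $J$ with $\mu\{I\supset J\}>0$. As $r$ is bounded, $Kf\ge c_J\int_Jf$ on $J$ for some $c_J>0$. So on $J$ the function $f$ either vanishes or has a positive lower bound. Connectedness of $(0,\pi)$ gives the first claim.

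Let the loop be stable and $f=Kf$. Then $\langle K|f|,|f|\rangle\ge\|f\|^2$, so $K|f|=|f|$. Thus $K$ fixes $f^+$ and $f^-$, and by the first claim one of them is zero. A kernel of dimension two or more would contain a nonzero function of mean zero, which is therefore impossible.
\end{proof}

\subsection{Elimination of the vertical coordinate}

Let $Z$ be the cone of even $H^1$ functions of mean zero which are nonincreasing on $(0,\pi)$. For $X\in\cO_\xi$, define
\[
W(X)=\inf_{z\in Z}B(X,z),\qquad B(X,z)=\tfrac12\|p\|^2+\int_Pr^{-1}d\mu .
\]

\begin{proposition}\label{prop:vertical}
The infimum is attained at a unique $z(X)$. This is the only $z\in Z$ for which $(X,z)$ is stable and $p=Kp$, and the loop $(X,z(X))$ is collision-free. The function $W$ is $C^1$, with
\[
W'(X)\varphi=-\int_Pr^{-3}\,\Delta X\cdot\Delta\varphi\,d\mu .
\]
If $X_n\rightharpoonup X$ weakly, with $X_n,X\in\cO_\xi$, then $z(X_n)\to z(X)$ uniformly and $W'(X_n)\to W'(X)$ in norm.
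\end{proposition}

\begin{proof}
The loop $(X,\cos t)$ is collision-free, so the infimum is finite. A minimizer $z$ exists by the direct method. Given $f\in L^2$ and $\eta>0$, replace $p$ by $p_\eta=(p^2+\eta f^2)^{1/2}$. By the triangle inequality in $\R^2$,
\[
\Big(\int_Ip_\eta\Big)^2\ge\Big(\int_Ip\Big)^2+\eta\Big(\int_If\Big)^2 .
\]
Minimality therefore gives
\[
\int_P\Big[r^{-1}-\Big(r^2+\eta\big(\textstyle\int_If\big)^2\Big)^{-1/2}\Big]d\mu\le\tfrac\eta2\|f\|^2 .
\]
Divide by $\eta/2$ and let $\eta\to0$. Fatou's lemma yields \eqref{eq:stable}. By Lemma \ref{lem:bounds}(iii), a stable loop with $X\in\cO_\xi$ is collision-free. Variations inside $Z$ now give $p\ge Kp$ and $\langle p,p-Kp\rangle=0$. By Lemma \ref{lem:PF}, $p$ is zero or locally positive, so $p=Kp$ in both cases.

Conversely, let $z\in Z$ be such that $(X,z)$ is stable and $p=Kp$. By \eqref{eq:convex},
\[
B(X,\tilde z)-B(X,z)\ge\tfrac12\langle(1-K)\tilde p,\tilde p\rangle\ge0\qquad(\tilde z\in Z),
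\]
so $z$ is a minimizer. If $\tilde z$ is another one, then $\tilde r=r$. Hence $\int_I\tilde p=\int_Ip$ for every $I$, and $\tilde p=K\tilde p=Kp=p$.

Let $X_n\rightharpoonup X$, so that $X_n\to X$ uniformly. Using $z(X)$ as a competitor gives $\limsup W(X_n)\le W(X)$. So $z(X_n)$ is bounded in $H^1$, and each weak limit point is a minimizer for $X$. Hence $z(X_n)\to z(X)$ uniformly, and the stated expression for $W'$ converges in norm. Finally, this expression is the derivative of $W$, because
\[
B(\tilde X,z(\tilde X))-B(X,z(\tilde X))\le W(\tilde X)-W(X)\le B(\tilde X,z(X))-B(X,z(X)).\qedhere
\]
\end{proof}

\subsection{Desingularization and the zero-finding problem}

For $\Omega\in[0,N]$, $\varepsilon\in[0,1/N]$ and $\sigma\in[0,1]$, define on $\cO_\xi$
\[
\Phi_{\Omega,\varepsilon,\sigma}(X)=\tfrac12\|V\|^2+\sigma W(X)-\varepsilon\sum_{k=1}^{N-1}\log\big(\xi_k\,y(s_k)\big).
\]
We look for zeros of $\nabla\Phi_{\Omega,\varepsilon,\sigma}$. The parameter $\sigma$ serves only to compute the degree. By Proposition \ref{prop:vertical}, the map $X-\nabla\Phi_{\Omega,\varepsilon,\sigma}(X)$ is continuous in all variables. It is compact on bounded sets where the numbers $\xi_ky(s_k)$ are bounded away from zero.

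Let $\cS=\cS(\xi)\subset[0,N]\times C^0$ be the set of all limits of sequences
\begin{equation}\label{eq:S}
\big(\Omega_n,(X_n,z(X_n))\big),\qquad\nabla\Phi_{\Omega_n,\varepsilon_n,1}(X_n)=0,\qquad0\le\varepsilon_n\to0 .
\end{equation}
This set is closed. Since $\varepsilon_n=0$ is allowed, it contains every stable solution of \eqref{eq:newton} with $X\in\cO_\xi$ and $z\in Z$. For $\cK\subset\cS$, we write $\cK_\Omega$ for the slice at $\Omega$.

The map
\begin{equation}\label{eq:duality}
(\Omega,X,z)\longmapsto(N-\Omega,\,-e^{iNt}\bar X,\,z)
\end{equation}
preserves $H$, $r$ and $|V|$, and multiplies $y(s_k)$ by $(-1)^k$. It therefore exchanges $\cS(\xi)$ and $\cS(\xi^*)$. Its effect on the motion $q$ is the reflection $x\mapsto-x$.

\section{Existence of a branch of solutions}\label{sec:branch}

\subsection{A priori bounds}

Put $t_1=\pi/(2N)$. Given a node $s_k$, let $e=(i\xi_k,0)\in\C\times\R$, and let $D$ be as in \eqref{eq:D}. Up to a fixed rotation and a time shift, $D$ is the inertial relative position of two bodies.

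\begin{lemma}\label{lem:apriori}
Let $\nabla\Phi_{\Omega,\varepsilon,\sigma}(X)=0$ and $U=(X,z(X))$. Then
\begin{equation}\label{eq:E}
\|V\|^2+\|p\|^2\le E:=CN^{2/3}\log N .
\end{equation}
For each node, with $b=2|y(s_k)|$, we have $D(0)=be$ and $e\cdot D'(0^+)=-2\varepsilon/b$. On $(0,t_1]$,
\begin{equation}\label{eq:kepler}
D_h''=\sigma(-2r^{-3}D_h+F_h),\qquad D_z''=-2r^{-3}D_z+F_z,\qquad|F|\le M,
\end{equation}
where $M>0$ depends only on $N$. The energy $h=\frac12|D_h'|^2+\sigma(\frac12D_z'^2-2/r)$ satisfies $|h|\le C_N$ there. Moreover $b\ge c_N\varepsilon^2$.
\end{lemma}

\begin{proof}
Testing with $X$ gives $\|V\|^2=\sigma\int r^{-3}|\Delta X|^2d\mu+\varepsilon(N-1)$. Also $\|p\|^2=\int r^{-3}(\Delta z)^2d\mu$, because $p=Kp$. So \eqref{eq:E} follows from Lemma \ref{lem:bounds}(ii).

Each term of the first variation vanishes on the omitted modes $e^{ilt}$, $l\in N\Z$. Hence, away from the points $\pm s_k$, the horizontal part of \eqref{eq:newton} holds with its right side multiplied by $\sigma$. At $\pm s_k$ the function $V$ jumps by $\mp i\varepsilon/y(s_k)$. Since $V(-t)=-\bar V(t)$, we have $D_h'(0^+)=V(s_k^+)+\bar V(s_k^-)$. This gives the value of $e\cdot D'(0^+)$.

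When the two bodies have parameters $t\pm s_k$, the others have parameters $t+s_j$, with $j\equiv k\pmod 2$ and $j\not\equiv\pm k\pmod{2N}$. For $|t|\le t_1$, a pair formed by one of the two and one of the others has $d\ge\pi/N$. Lemma \ref{lem:bounds}(iii) bounds its distance below, which proves \eqref{eq:kepler}.

Now $h'=\sigma F\cdot D'$, so the oscillation of $h$ is at most $C_N$. At some time in $[t_1/2,t_1]$, both $|D'|$ and $1/r$ are at most $C_N$. Hence $|h|\le C_N$. At $t=0^+$ this gives $4\varepsilon^2/b^2\le4/b+C_N$, and the last claim follows.
\end{proof}

\begin{lemma}\label{lem:sturm}
In Lemma \ref{lem:apriori}, let $\sigma=1$. Let $a$ be a unit vector with $a\cdot D(0)\ge0$ and $a\cdot D'(0^+)\le0$. Then $a\cdot D(t)\le a\cdot D(0)+Mt^2$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
The function $\psi=a\cdot D-a\cdot D(0)-Mt^2$ satisfies
\[
\psi''+2r^{-3}\psi\le-M,\qquad\psi(0)=0,\qquad\psi'(0^+)\le0 .
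\]
So it is negative for small $t>0$. Suppose that it has a first zero $t_*\in(0,t_1]$. Multiplying by $\psi$ and integrating gives
\[
\int_0^{t_*}\psi'^2<2\int_0^{t_*}r^{-3}\psi^2 .
\]
Define $f(s_k\pm t)=\psi'(t)/2$ for $0<t<t_*$, and $f=0$ elsewhere. Then $\|f\|^2=\frac12\int_0^{t_*}\psi'^2$. The pairs $(k,t)$ and $(N-k,\pi-t)$ with $0<t<t_*$ contribute $\int_0^{t_*}r^{-3}\psi^2$ to $\langle Kf,f\rangle$. This contradicts \eqref{eq:stable}.
\end{proof}

\subsection{Removing the barrier}

A \emph{generalized solution} is a continuous motion that solves Newton's equations except at isolated collision times, with the following properties. All collisions are binary, though several may be simultaneous. The center of mass of each colliding pair, and each body not in collision, is $C^2$ across the collision. For each colliding pair, the direction of the relative position and the two body energy have the same finite limits from both sides. This is the elastic bounce of the Levi-Civita regularization.

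\begin{proposition}\label{prop:limit}
Let $(\Omega,U)\in\cS$. Then $X\in H$, $z\in Z$ and $\xi_ky(s_k)\ge0$ for all $k$. The loop $U$ is stable and satisfies \eqref{eq:K} and \eqref{eq:E}. It defines a generalized solution, whose collisions correspond to the nodes with $y(s_k)=0$. At such a node,
\begin{equation}\label{eq:flat}
\int_{s_k-t}^{s_k+t}p=O(t^{5/3}),\qquad\int_{s_k-t}^{s_k+t}u=O(t^{5/3})\qquad(t\to0^+).
\end{equation}
In particular, there is no collision if $z\ne0$, or if $u$ or $-u$ is locally positive.
\end{proposition}

\begin{proof}
Take a sequence as in \eqref{eq:S}. By \eqref{eq:E} it also converges weakly in $H^1$. This gives the first assertions and \eqref{eq:E}, and Fatou's lemma gives stability.

Each $U_n$ satisfies \eqref{eq:K}, because the barrier does not involve $x$. Test these identities against a bounded $f$. On $\{d\ge\delta\}$ the integrands converge uniformly, by Lemma \ref{lem:bounds}(iii). On $\{d\le\delta\}$ they are bounded by $\|f\|_\infty r_n^{-2}d$. By Cauchy--Schwarz and Lemma \ref{lem:bounds}(i),(ii), the integral of this bound is $O(\sqrt\delta)$, uniformly in $n$. So \eqref{eq:K} passes to the limit.

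By Lemma \ref{lem:bounds}(iii), a collision can only involve the two bodies with parameters $\pm s_k$, where $y(s_k)=0$. Near any other parameter, the forces converge uniformly and the jumps of $V_n$ tend to zero, so \eqref{eq:newton} holds. For a colliding pair, the mutual forces cancel and so do the two jumps. Hence its center of mass is $C^2$.

Fix a node with $y(s_k)=0$, so that $b_n\to0$. Write
\[
D_n'(0^+)=-j_ne+v_ne_n,\qquad j_n,v_n\ge0,
\]
with $e_n$ a unit vector orthogonal to $e$. The bound on $h$ gives $b_n(j_n^2+v_n^2)\to4$. Along a subsequence,
\[
e_n\to e^\perp,\qquad b_nv_n^2\to4\cos^2\beta,\qquad b_nj_n^2\to4\sin^2\beta,\qquad\beta\in[0,\pi/2].
\]
Consider the Laplace vector $A=D'\times(D\times D')-2D/r$. By \eqref{eq:kepler},
\[
A'=2(D'\cdot F)D-(D\cdot F)D'-(D\cdot D')F .
\]
Since $r_n$ is bounded and $|D_n'|^2\le4/r_n+C_N$, the $A_n$ are uniformly Lipschitz on $(0,t_1]$. Moreover
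\[
A_n(0^+)=(b_nv_n^2-2)e+b_nj_nv_ne_n\longrightarrow-2\nu,\qquad\nu:=-\cos2\beta\,e-\sin2\beta\,e^\perp .
\]
As $D_n\to D$ in $C^2_{\rm loc}(0,t_1]$, the limit satisfies $A=-2\nu+O(t)$.

For the limit, $r(0)=0$ and $|D'|=O(r^{-1/2})$, so $r=O(t^{2/3})$. Also $r\ge c_Nt$, so $|D'|=O(t^{-1/2})$. The vector $D\times D'$ tends to zero and has derivative $D\times F$, so it is $O(t^{5/3})$. The definition of $A$ now gives
\[
D/r=\nu+O(t).
\]
Apply Lemma \ref{lem:sturm} to $D_n$, with $a=e$ and with $a=-e_n$. In the limit, $e\cdot D\le Mt^2$ and $e^\perp\cdot D\ge-Mt^2$. Dividing by $r$ and letting $t\to0$ gives $\cos2\beta\ge0$ and $\sin2\beta\le0$. Therefore $\beta=0$, and
\begin{equation}\label{eq:bounce}
D/r=-e+O(t),\qquad D=-re+O(t^{5/3}).
\end{equation}
The energy has a limit at $0^+$, since $h'=F\cdot D'$ is integrable. The symmetry $D(-t)=(-\bar D_h(t),-D_z(t))$ gives the same direction and energy at $0^-$.

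Finally, $\Delta z=D_z$ and $\Delta x=\Re(e^{i\Omega t}D_h)$, so \eqref{eq:bounce} implies \eqref{eq:flat}. If $z\ne0$, then $p$ is locally positive by Lemma \ref{lem:PF}. A locally positive function cannot satisfy the estimate in \eqref{eq:flat}, which proves the last assertion.
\end{proof}

\subsection{The ends of the branch}

\begin{lemma}\label{lem:ends}
Every element of $\cS_0$ is a chain of type $\xi$. Every element of $\cS_N$ is, in the inertial frame, a chain of type $\xi^*$.
\end{lemma}

\begin{proof}
For $\Omega=0$, both $u$ and $p$ lie in $\ker(1-K)$. Suppose that both vanish. Then $r=|\Delta y|$. For fixed $k$, the function $\Delta y$ is even in $t$ with mean zero, so it vanishes at some $t\in(0,\pi)$. This contradicts Lemma \ref{lem:bounds}(iii). By Lemma \ref{lem:PF}, $(u,p)$ is therefore a unit vector times a locally positive function. Proposition \ref{prop:limit} excludes collisions, which proves the first claim. The second follows from \eqref{eq:duality}.
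\end{proof}

We call $\xi$ \emph{resonant at} $l\in\{1,\dots,N-1\}$ if the numbers $\xi_k\sin(ls_k)$ are all nonnegative or all nonpositive. Exactly $2^{\gcd(l,N)}$ types are resonant at $l$. We call $\xi$ \emph{degenerate} if it is resonant at some $l$ with $\gcd(l,N)>1$. There are at most $N2^{N/2}$ degenerate types, and none if $N$ is prime.

For $\gcd(l,N)=1$, the loop $(Re^{ilt},0)$ is a rigidly rotating regular $N$-gon. It solves \eqref{eq:newton} exactly when
\begin{equation}\label{eq:radius}
(l-\Omega)^2|R|^3=\frac14\sum_{k=1}^{N-1}\frac1{\sin s_k}.
\end{equation}

\begin{lemma}\label{lem:compact}
Closed bounded subsets of $\cS$ are compact. If $\xi$ is not resonant, then $\cS$ is compact. If $\xi$ is not degenerate, there is $\rho$ such that every element of $\cS$ with $\|U\|_\infty\ge\rho$ is a polygon $(Re^{ilt},0)$, where $\xi$ is resonant at $l$ and $|\Omega-l|<1/2$.
\end{lemma}

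\begin{proof}
The first claim follows from \eqref{eq:E}. Consider a sequence in $\cS$ with $\|U_n\|_\infty\to\infty$ and $\Omega_n$ convergent. We have $\|V\|^2=\pi\sum(l-\Omega)^2c_l^2\le E$. So $\Omega_n$ tends to some $l\in\{1,\dots,N-1\}$, and $X_n=R_ne^{ilt}+Y_n$, where $|R_n|\to\infty$, and $Y_n$ is bounded in $H$ and has no mode $l$. The sign constraints force $\xi$ to be resonant at $l$.

If $\gcd(l,N)=1$, then $r_n\ge c_N|R_n|$ for large $n$. So $\|K_n\|<1$ and $z_n=0$. The right sides of \eqref{eq:newton} for $X_n$ and for $R_ne^{ilt}$ differ in $L^2$ by at most $C_N|R_n|^{-3}\|Y_n\|$, and the second is a multiple of $e^{ilt}$. Projecting onto the other modes gives $\frac14\|Y_n\|\le C_N|R_n|^{-3}\|Y_n\|$. Thus $Y_n=0$ for large $n$.
\end{proof}

\subsection{Computation of the degree}

\begin{proposition}\label{prop:index}
One can assign an integer $\ind\cK$ to each compact, relatively open subset $\cK$ of a slice $\cS_\Omega$, so that:
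\begin{enumerate}
\item[(i)] $\ind$ is additive on disjoint unions, and $\ind\emptyset=0$;
\item[(ii)] if $\cK$ is compact and relatively open in $\cS\cap\{\Omega_1\le\Omega\le\Omega_2\}$, then $\ind\cK_{\Omega_1}=\ind\cK_{\Omega_2}$;
\item[(iii)] $\ind\cS_\Omega=1$ whenever $\Omega\notin\{1,\dots,N-1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cK$ be as in (ii), allowing $\Omega_1=\Omega_2$. Choose a bounded open neighborhood $\cN$ of $\cK$ in $[\Omega_1,\Omega_2]\times C^0$ whose closure meets $\cS$ only in $\cK$. For small $\varepsilon>0$, no zero of $\nabla\Phi_{\Omega,\varepsilon,1}$ gives a point of $\partial\cN$. Otherwise \eqref{eq:E} would produce a limit in $\cS\cap\partial\cN$.

For $\varepsilon$ in a compact interval of such values, the zeros in $\cN$ are bounded and satisfy $b\ge c_N\varepsilon^2$ at every node. They therefore form a compact set, with $X\in\cO_\xi$. So the Leray--Schauder degree of $\nabla\Phi_{\Omega,\varepsilon,1}$ on the open set
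\[
\{X\in\cO_\xi:\ (\Omega,(X,z(X)))\in\cN\}
\]
is defined. By homotopy invariance it depends neither on $\Omega$ nor on the small $\varepsilon$. By excision it does not depend on $\cN$. This defines $\ind$ and proves (i) and (ii).

If $\Omega\notin\{1,\dots,N-1\}$, then $\|V\|$ is an equivalent norm on $H$. By Lemma \ref{lem:apriori}, $\cS_\Omega$ is compact, and for fixed $\varepsilon>0$ the zeros for all $\sigma\in[0,1]$ form a compact subset of $\cO_\xi$. So $\ind\cS_\Omega$ is the total degree at $\sigma=0$. There $\Phi$ is strictly convex, and tends to $+\infty$ at infinity and at $\partial\cO_\xi$. It has exactly one critical point, with positive definite Hessian. The degree is therefore one.
\end{proof}

\section{Proof of the main results}\label{sec:main}

A \emph{continuum} is a compact connected set. We use Whyburn's separation lemma \cite[Lemma 29.1]{Deimling}. It says that if $A,B$ are disjoint closed subsets of a compact metric space $S$, and no continuum in $S$ meets both, then $S$ is a disjoint union of compact sets $S_A\supset A$ and $S_B\supset B$.

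\subsection{From a chain to its dual}

\begin{theorem}\label{thm:dual}
Let $N\ge3$.
\begin{enumerate}
\item[(i)] If $\xi$ is not resonant, a continuum in $\cS(\xi)$ joins a chain of type $\xi$ at $\Omega=0$ to a chain of type $\xi^*$ at $\Omega=N$.
\item[(ii)] If $\xi$ is resonant but not degenerate, then either the same holds, or a chain of type $\xi$ and a chain of type $\xi^*$ are each joined by a continuum in $\cS(\xi)$ to a rotating regular $N$-gon.
\end{enumerate}
All members of these continua are generalized solutions, and those which are not horizontal are collision-free.
\end{theorem}

\begin{proof}
Take $\rho$ from Lemma \ref{lem:compact}, and put
\[
S=\cS\cap\{\|U\|_\infty\le\rho\},\qquad A=\cS_0,\qquad B=\cS_N\cup\big(\cS\cap\{\|U\|_\infty=\rho\}\big).
\]
The second part of $B$ consists of polygons, and is empty in case (i). Suppose that no continuum in $S$ meets both $A$ and $B$. Then $S_A$ is compact and open in $\cS$, contains $\cS_0$, and has empty slice at $N$. Proposition \ref{prop:index} gives $1=\ind\cS_0=\ind\emptyset=0$, a contradiction. The same argument applies with $0$ and $N$ exchanged. Lemma \ref{lem:ends} and Proposition \ref{prop:limit} give the remaining assertions.
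\end{proof}

Rotating regular $N$-gons all agree up to scaling, isometry and labelling. So in both cases the two chains lie in one continuation class, which is Theorem \ref{thm:intro}(a).

\subsection{Absence of collisions for almost every type}

Let $L=\lfloor N^{1/4}\rfloor$. We call $\xi$ \emph{mixed} if any $L$ consecutive entries contain four consecutive equal signs and four consecutive alternating signs. This property is invariant under duality. Splitting each window into disjoint blocks of four shows that the proportion of types that are not mixed is at most $2N(7/8)^{\lfloor L/4\rfloor}$.

\begin{theorem}\label{thm:free}
There is $N_0$ such that the following holds for $N\ge N_0$ and every mixed type $\xi$. All elements of $\cS(\xi)$ are collision-free, and those with $N^{-1/2}\le\Omega\le N-N^{-1/2}$ have $z\ne0$. Moreover, $\cS(\xi)$ contains a continuous path from a chain of type $\xi$ at $\Omega=0$ to a chain of type $\xi^*$ at $\Omega=N$.
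\end{theorem}

\begin{proof}
We write $a\lesssim b$ for $a\le C(\log N)^Cb$.

\emph{Step 1: a Poincar\'e inequality.} Let $X\in H$ satisfy $\xi_ky(s_k)\ge0$ for all $k$, and let $0<\Omega\le N/2$. We claim that
\begin{equation}\label{eq:poincare}
\Omega\|X\|\le CL\|V\|,\qquad\|y\|\le C\frac LN\|y'\| .
\end{equation}
Put $\theta=\Omega\pi/N\le\pi/2$ and $Y=e^{-i\Omega t}X$, so that $|Y'|=|V|$. Divide $[0,\pi]$ into intervals $J$ of length at most $CL/N$, each containing $L$ nodes, and put $\omega_J=\int_J|V|$. In $J$, choose nodes $s_{k-1},\dots,s_{k+2}$ at which $\xi$ alternates.

At these nodes, $y_j:=y(s_j)$ differs from $\Im(e^{ij\theta}Y(s_k))$ by at most $\omega_J$. Hence
\[
|y_{j+1}+y_{j-1}-2\cos\theta\,y_j|\le4\omega_J,\qquad j=k,k+1 .
\]
The three terms on the left have the same sign, so $|y_k|,|y_{k+1}|\le4\omega_J$. The identity $w\sin\theta=\Im(e^{i\theta}w)-e^{-i\theta}\Im w$, applied to $w=X(s_k)$, then gives $\sup_J|X|\le C\omega_J/\theta$. Squaring, integrating and summing over $J$ proves the first inequality. The second holds because $y$ has a zero in each $J$.

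Applying \eqref{eq:poincare} to $X=\pm e^{ilt}$ and $\Omega=l$ shows that $\xi$ is not resonant at any $l\le N/2$. By \eqref{eq:duality}, it is not resonant at all.

\emph{Step 2: horizontal solutions have small frequency.} In view of Proposition \ref{prop:limit}, Lemma \ref{lem:ends} and \eqref{eq:duality}, we need only consider $(\Omega,U)\in\cS$ with $z=0$ and $0<\Omega\le N/2$.

The set $G=\{d\ge1\}$ has $\mu(G)\ge cN$. Lemma \ref{lem:bounds}(i) gives $\int_Gr^{-3}d\mu\le C$, and clearly $\int_Pr^2d\mu\le CN\|X\|^2$. By H\"older's inequality, $\mu(G)\le(\int_Gr^{-3})^{2/5}(\int_Gr^2)^{3/5}$. Therefore $\|X\|\ge cN^{1/3}$, while $\|V\|\lesssim N^{1/3}$ by \eqref{eq:E}.

Recall that $V=(x'+\Omega y)+i(y'-\Omega x)$. From \eqref{eq:poincare} we obtain in turn
\[
\Omega\lesssim L,\quad\|y'\|\lesssim LN^{1/3},\quad\|y\|\lesssim L^2N^{-2/3},\quad\|x\|\ge cN^{1/3},\quad\|u\|\lesssim N^{1/3}.
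\]
Stability and \eqref{eq:K} give
\begin{equation}\label{eq:area}
0\le\langle u,g\rangle=2\Omega\langle u,y\rangle-\Omega^2\|x\|^2,
\end{equation}
so $\Omega\lesssim L^2/N$. Since $\|x\|\le\|u\|$, this improves the bound on $y'$ to $\|y'\|\lesssim N^{1/3}$. Using \eqref{eq:poincare} and \eqref{eq:area} once more, we get
\begin{equation}\label{eq:small}
\Omega\lesssim L/N\le N^{-3/4},\qquad\|X\|_\infty\lesssim N^{1/3}.
\end{equation}
For large $N$ this proves the assertion that $z\ne0$.

\emph{Step 3: the source $g$ is small.} We show that $|y(s)|\lesssim N^{5/6}\sin s$. On $[t_1,\pi-t_1]$ this follows from $|y(s)|\le\|y'\|\min(s,\pi-s)^{1/2}$.

For $0\le s\le t_1$, the pairs containing the parameter $s$ are the points $(k,s+s_k)\in P$. They form a set $G'$ with $\mu(G')\le1$, on which $I\supset[t_1,3t_1]$. Testing \eqref{eq:stable} with the indicator of $[t_1,3t_1]$ gives $\int_{G'}r^{-3}d\mu\le CN$. By \eqref{eq:newton} and H\"older's inequality,
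\[
\int_0^{t_1}|Y''|\le2\int_{G'}r^{-2}d\mu\le CN^{2/3}.
\]
The mean of $|Y'|$ on $[0,t_1]$ is at most $t_1^{-1/2}\|V\|\lesssim N^{5/6}$. So $|V|\lesssim N^{5/6}$ on $[0,t_1]$, and the same bound holds for $y'$. The argument near $\pi$ is identical. Together with \eqref{eq:small} and $\int_0^\pi x=0$, this gives
\begin{equation}\label{eq:g}
|g(s)|\lesssim N^{1/12}\sin s .
\end{equation}

\emph{Step 4: $x$ is monotone.} We have $\int_0^\pi|u|\ge\|x\|_\infty\ge cN^{1/3}$ and $\|u\|\lesssim N^{1/3}$. So, with $\delta=(\log N)^{-C}$ for a suitable $C$, we have $\int_\delta^{\pi-\delta}|u|\ge cN^{1/3}$. After changing the signs of $u$ and $g$ if necessary, $\int_\delta^{\pi-\delta}u^+\ge cN^{1/3}$.

Let $s\le\pi/2$. If $|s_k-\pi/2|\le\delta/4$ and $|t-s_k|\le\frac12\min(s,\delta)$, then $I$ contains both $s$ and $[\delta,\pi-\delta]$. For $s\ge\pi/2$, replace the second condition by $|\pi-t-s_k|\le\frac12\min(\pi-s,\delta)$. In both cases these pairs have measure $\gtrsim N\sin s$. Since $r^{-3}\gtrsim1/N$ by \eqref{eq:small}, we obtain
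\[
Ku^+(s)\gtrsim N^{1/3}\sin s .
\]
By \eqref{eq:g}, $Ku^++g$ is locally positive for large $N$. Pairing $u=Ku+g$ with $u^-$ gives
\[
\langle Ku^++g,u^-\rangle=\langle Ku^-,u^-\rangle-\|u^-\|^2\le0 .
\]
Hence $u^-=0$, and $u=Ku^++g$ is locally positive. By Proposition \ref{prop:limit}, there is no collision.

\emph{Step 5: paths.} The set $\cS$ is now exactly the set of stable solutions with $X\in\cO_\xi$ and $z\in Z$. Near any of them, \eqref{eq:newton} is a real analytic Fredholm equation, and the $C^0$ and $H^1$ topologies agree on its solutions. Lyapunov--Schmidt reduction identifies these solutions with a finite dimensional real analytic set.

The operator $K$ is compact and depends analytically on $U$. By Lemma \ref{lem:PF}, either $\|K\|<1$ nearby, or $\|K\|$ is a simple eigenvalue and so is analytic nearby. By the same lemma, $\cS$ is cut out by the inequalities
\[
\|K\|\le1,\qquad z(0)\ge z(\pi),\qquad0\le\Omega\le N .
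\]
Thus $\cS$ is locally semianalytic. Semianalytic sets are triangulable \cite{Loj}, so $\cS$ is locally path connected. The continuum of Theorem \ref{thm:dual}(i) therefore lies in a path component.
\end{proof}

The path meets every frequency in $[0,N]$. If $\Omega=Na/b$ with $a,b$ integers and $\gcd(b,N)=1$, then $q_{jb}(t)=q_0(t+jb\tau)$. So, as for Marchal's family, a dense set of frequencies gives choreographies in the inertial frame.

\subsection{From the regular polygon to a chain}

From now on $\xi=(1,\dots,1)$. This type is resonant only at $l=1$, since $\sum_k\sin s_k\sin ls_k=0$ for $2\le l\le N-1$.

The isometry $X\mapsto-X(\cdot+\pi)$ preserves $\cO_\xi$ and $\Phi$, because $z\mapsto-z(\cdot+\pi)$ preserves $Z$. Hence $\nabla\Phi$ maps its fixed subspace into itself. We replace $H$ by this subspace and keep the notation $\cS$. The results of Section \ref{sec:branch} hold with the same proofs. By uniqueness of $z(X)$, the elements of $\cS$ now satisfy
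\begin{equation}\label{eq:anti}
U(t+\pi)=-U(t).
\end{equation}

Let $\Gamma_\Omega=(Re^{it},0)$, with $R>0$ given by \eqref{eq:radius}. Its mutual distances $r_k$ are constant. Put $\lambda_l=2\sum_kr_k^{-3}\sin^2(ls_k)$. Then $\lambda_{\pm1}=(1-\Omega)^2$, and $\lambda_l<l^2\lambda_1$ for $|l|\ge2$. The operator $K$ has eigenfunctions $\sin ls$, with eigenvalues $\lambda_l/l^2$. So $\|K\|=(1-\Omega)^2$, and $\cS$ contains the closed sets
\begin{align*}
\cT&=\{(\Omega,\Gamma_\Omega):1<\Omega\le2\},\\
\cP&=\{(\Omega,\Gamma_\Omega):0\le\Omega<1\}\cup\{(0,\Gamma^\alpha):0\le\alpha\le\pi\}.
\end{align*}
Here $\Gamma^\alpha=R(\cos\alpha\cos t+i\sin t,\ \sin\alpha\cos t)$ is $\Gamma_0$ rotated about the $y$-axis.

\begin{lemma}\label{lem:isolated}
The set $\cP$ is open in $\cS$, and $\ind\cP_{1/2}=1$.
\end{lemma}

\begin{proof}
The Hessian of $X\mapsto\cA(X,0)$ at $\Gamma_\Omega$, in the direction $\varphi=\sum c_le^{ilt}$, is
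\begin{equation}\label{eq:hessian}
Q(\varphi)+3\int_Pr^{-5}(\Delta X\cdot\Delta\varphi)^2d\mu,\qquad Q(\varphi)=\pi\sum_l\big((l-\Omega)^2-\lambda_l\big)c_l^2 .
\end{equation}
For $0\le\Omega<1$ we have $|l-\Omega|\ge|l|(1-\Omega)$. So $Q\ge0$, and $Q$ can vanish only on the span of $e^{\pm it}$. On that span, $\Delta X\cdot\Delta\varphi=4R\sin^2s_k\,(c_1-c_{-1}\cos2t)$. Hence the Hessian is positive definite. By the implicit function theorem, the only horizontal solutions nearby are the polygons $\Gamma_{\Omega'}$.

For $0<\Omega<1$, nearby loops have $\|K\|<1$, so $z(X)=0$. This proves openness at these points. It also shows that $\Gamma_{1/2}$ is a nondegenerate minimum of $\Phi_{1/2,0,1}$, so $\ind\cP_{1/2}=1$.

Now let $(\Omega_n,U_n)\to(0,\Gamma^\alpha)$ in $\cS$. By \eqref{eq:newton}, the convergence is $C^2$. If $\Omega_n=0$, then $U_n$ is a chain. Rotating it about the $y$-axis gives horizontal solutions that tend to $\Gamma_0$. These equal $\Gamma_0$ for large $n$, so $(0,U_n)\in\cP$.

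If $\Omega_n>0$, then $g_n/\Omega_n$ tends to $2R\sin s$ in $C^1$, and vanishes at $0$ and $\pi$. So $g_n>0$ on $(0,\pi)$ for large $n$. But $\langle p_n,g_n\rangle=\langle p_n,(1-K_n)u_n\rangle=0$. Hence $z_n=0$ and $\alpha\in\{0,\pi\}$. The inequality $\langle u_n,g_n\rangle\ge0$ forces $\alpha=0$. Thus $U_n=\Gamma_{\Omega_n}$ for large $n$.
\end{proof}

\begin{lemma}\label{lem:small}
If $N\in\{3,4\}$, then $\cS_0\subset\cP$.
\end{lemma}

\begin{proof}
Rotate a given chain in $\cS_0$ to the form $(x+iy,0)$, with $x'<0$ on $(0,\pi)$. Its form splits as $Q(\tilde x+i\tilde y)=Q(\tilde x)+Q(\tilde y)$, where $Q(\varphi)=\|\varphi'\|^2-\int_Pr^{-3}(\Delta\varphi)^2d\mu$. By \eqref{eq:newton}, $x$ and $y$ lie in the kernel of $Q$ on even and on odd functions respectively.

It suffices to prove $Q(\sin t)\ge0$. Indeed, $Q(\cos t)\ge0$ by stability, so \eqref{eq:convex} then gives $\cA(\Gamma_0)\ge\cA(U)$. The reverse inequality follows from \eqref{eq:convex} and \eqref{eq:hessian}. So $U$ and $\Gamma_0$ have the same distances. By \eqref{eq:hessian}, $X$ then has only the modes $\pm1$, and hence $U=\Gamma_0$.

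We first observe that
\begin{equation}\label{eq:dirichlet}
Q(\varphi)\ge0\quad\text{if $\varphi$ is odd and vanishes at all nodes.}
\end{equation}
For each pair, either $t\pm s_k$ lie in the same half of the circle, or the midpoint of $I$ is a node. In both cases $|\Delta\varphi|\le\int_I|\varphi'|$, and \eqref{eq:stable} applies.

If $N=3$, then $y(s_1)=y(s_2)$ by \eqref{eq:anti}. So $\sin t$ minus a multiple of $y$ vanishes at the nodes, and we are done.

Let $N=4$. For $t\in[0,\pi/4]$, put $(x_0,y_0)=(x,y)(t)$ and $(x_1,y_1)=(x,y)(\pi/2-t)$. The bodies are at $\pm w_0$ and $\pm w_1$, where $w_0=x_0+iy_0$, $w_1=x_1-iy_1$ and $x_0\ge x_1\ge0$. Define an odd $\pi$-antiperiodic function $\tilde y$ by
\[
\tilde y_0=\min(|y_0|,|y_1|),\qquad\tilde y_1=\max(|y_0|,|y_1|).
\]
It has the same kinetic energy and the same node values as $y$. Consider the two pairs of numbers
\[
\{|w_0|^2,|w_1|^2\}\qquad\text{and}\qquad\{|w_0\pm w_1|^2\}=\{|w_0|^2+|w_1|^2\pm2(x_0x_1-y_0y_1)\}.
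\]
Replacing $y$ by $\tilde y$ preserves the sum of each pair, and does not increase the absolute value of its difference. By convexity, the potential does not increase. With \eqref{eq:convex} and \eqref{eq:dirichlet},
\[
0\ge\cA(x+i\tilde y,0)-\cA(x+iy,0)\ge\tfrac12Q(\tilde y-y)\ge0 .
\]
So $\tilde r=r$, which means that $(\tilde y_0,\tilde y_1)=\pm(y_0,y_1)$ at each time. Near $t=\pi/4$ the sign is $+$. Also $\tilde y-y$ gives equality in \eqref{eq:dirichlet}, so its two components solve a linear second order system on $(0,\pi/4)$. They vanish near $\pi/4$, hence everywhere. Thus $0\le y_0\le y_1$.

Now consider the solution $\hat X=-iX(\cdot+\pi/2)$, whose real part is $\hat x=y(\cdot+\pi/2)$. At the parameters $t,\ \pi/2-t,\ \pi/2+t,\ \pi-t$, this function takes the nonincreasing values $y_1,y_0,-y_0,-y_1$. So $\int_I\hat u\ge0$ for every $I$, and $\hat u=\hat K\hat u\ge0$. By Lemma \ref{lem:PF}, $\hat u$ is locally positive, and Schur's test gives $\|\hat K\|\le1$. Applying this to the derivative of $\cos t=\sin(t+\pi/2)$ yields $Q(\sin t)\ge0$.
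\end{proof}

\begin{theorem}\label{thm:polygon}
For every $N\ge3$, a continuum of generalized solutions joins a rotating regular $N$-gon to a chain which is not a uniform circular motion. Its non-horizontal members are collision-free. The chain has the alternating type $((-1)^k)_k$ or the constant type. For $N\le4$ it has the alternating type. In particular, for $N=4$ it has the type and the symmetries of Gerver's super-eight.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:compact}, for large $\rho$ every element of $\cS$ with $\|U\|_\infty\ge\rho$ lies in $\cP\cup\cT$. By Lemma \ref{lem:isolated}, the set
\[
S=(\cS\setminus\cP)\cap\{\|U\|_\infty\le\rho\}
\]
is compact. Put $A=\cT\cap S$ and $B=S_0\cup S_N$, and suppose that no continuum in $S$ meets both.

Then $S_B$ is compact and open in $\cS$, and contains $\cS_N$. So its slice at $1/2$ has index one. The part of $S_A$ over $[0,1/2]$ is compact and relatively open, with empty slice at $0$. So its slice at $1/2$ has index zero. Therefore
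\[
1=\ind\cS_{1/2}=\ind\cP_{1/2}+\ind(S_A)_{1/2}+\ind(S_B)_{1/2}=2,
\]
a contradiction.

Hence a continuum joins $\cT$ to $\cS_N$ or to $\cS_0\setminus\cP$. By Lemma \ref{lem:ends}, the first set consists of chains of alternating type, and the second of non-circular chains of constant type. For $N\le4$ the second set is empty, by Lemma \ref{lem:small}. For $N=4$, the map \eqref{eq:duality} preserves \eqref{eq:anti}. So the chain has type $(-1,1,-1)$, and its bodies form a parallelogram at all times. This is the class of the super-eight \cite{Shibayama,Yu2}.
\end{proof}

\section{Future work}\label{sec:future}

We expect Lemma \ref{lem:small} to hold for every $N$, so that the circle is the only chain of constant type satisfying \eqref{eq:anti}. Theorem \ref{thm:polygon} would then always lead to the alternating type. We have not proven this for $N\ge5$.

More generally, let $\gcd(l,N)=1$ and $\xi_k=\operatorname{sign}\sin(ls_k)$. If the slice $\cS(\xi)_l$ is empty, then the second alternative of Theorem \ref{thm:dual}(ii) holds, and chains of types $\xi$ and $\xi^*$ are both joined to the polygon. The connections suggested by \cite{CF} thus reduce, up to regularized collisions, to a nonexistence statement at a single frequency.

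The threshold $N_0$ in Theorem \ref{thm:free} is large, and we have not estimated it. For small $N$, the validated continuation of \cite{Source} could decide which branches really meet a collision. Finally, it would be very interesting to know whether each type contains only one chain, up to isometry.

\end{document}
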